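\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\SSS}{\mathcal S}
\newcommand{\XXX}{\mathcal X}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lin}{\mathrm{lin}}

\begin{document}

\title{Commuting rational maps and quotients of algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe a way to extract an algebraic group from two commuting dominant
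rational self-maps of a complex variety. It extends the theorem of Fatou, Julia
and Ritt to dimensions two and three: if the maps are not both birational and have
no common iterate, then they preserve a common fibration, or they descend from
affine maps of a torus or an abelian variety. The conclusion is valid in every
dimension when one of the maps is a polarized endomorphism, and in particular for
endomorphisms of projective space.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $A$ be an algebraic torus $(\C^\times)^n$ or a complex abelian variety. An
\emph{affine map} of $A$ is an isogeny $A\to A$ followed by a translation. Dominant
rational self-maps $f,g$ of a complex variety $X$ form a \emph{pair of affine type}
if $X$ can be identified birationally with the quotient of some such $A$ by a finite
group of affine automorphisms, in such a way that $f$ and $g$ are induced by affine
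maps of $A$.

On $\P^1$, this construction produces the power maps, the Chebyshev maps and the
Latt\`es maps. After the work of Julia~\cite{Julia} and Fatou~\cite{Fatou},
Ritt showed that it accounts for all the nontrivial commutation relations in one
variable. Another proof was given by Eremenko~\cite{Eremenko}.

\begin{theorem}[\cite{Ritt}]\label{thm:Ritt}
Two commuting rational functions of degree at least $2$ either have a common
iterate or form a pair of affine type.
\end{theorem}

The corresponding problem in several variables asks which rational maps commute;
see Veselov~\cite{Veselov} for its role in the theory of integrable maps. The
\emph{degree} of a dominant rational self-map is the number of points in its
general fiber. We say that $f$ and $g$ \emph{preserve a common fibration} if there
are a dominant rational map $\pi\colon X\dashrightarrow B$ with
$0<\dim B<\dim X$ and rational self-maps $f_B,g_B$ of $B$ such that
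$\pi f=f_B\pi$ and $\pi g=g_B\pi$. Our first result concerns arbitrary rational
maps.

\begin{theorem}\label{thm:main}
Let $X$ be a complex variety of dimension at most $3$, and let $f,g$ be commuting
dominant rational self-maps of $X$ that are not both birational. Then at least one
of the following holds.
\begin{itemize}
\item[(a)] We have $f^i=g^j$ for some integers $i,j\ge 0$ with $(i,j)\ne(0,0)$.
\item[(b)] The maps $f$ and $g$ preserve a common fibration.
\item[(c)] The pair $f,g$ is of affine type.
\end{itemize}
\end{theorem}

An endomorphism $f$ of a projective variety is \emph{polarized} if $f^*H\sim qH$
for an ample divisor $H$ and an integer $q>1$. Every endomorphism of $\P^n$ of
degree greater than $1$ has this property. In the presence of such a map, the
restriction on the dimension disappears.

\begin{theorem}\label{thm:main2}
Let $f$ be a polarized endomorphism of a normal complex projective variety $X$ of
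any positive dimension, and let $g$ be a dominant rational self-map of $X$ that
commutes with $f$. Then {\rm (a)}, {\rm (b)} or {\rm (c)} holds.
\end{theorem}

Let $\lambda(f)$ denote the first dynamical degree of $f$. For a birational map of
a surface with $\lambda(f)>1$, the alternatives (a) and (b) cannot occur, and
Theorem~\ref{thm:main} turns into a characterization of the Kummer examples and of
the quotients of monomial maps.

\begin{corollary}\label{cor:main}
Let $f$ be a birational self-map of a complex projective surface $X$ with
$\lambda(f)>1$. Then $f$ commutes with a dominant rational self-map of degree
greater than $1$ if and only if, up to birational conjugacy, $X$ is the quotient of a
torus or an abelian surface $A$ by a finite group of affine automorphisms and $f$ is
induced by an affine automorphism of $A$. In that case, $\lambda(f)$ is an algebraic
unit of degree at most $4$.
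\end{corollary}

Thus no map of degree greater than $1$ commutes with a H\'enon map, or with a surface
automorphism whose dynamical degree is a Salem number of degree at least $6$.

Earlier classifications in higher dimension deal with two holomorphic maps or with
two birational maps. Dinh~\cite{Dinh} studied the commuting polynomial maps of
$\C^2$ that extend to $\P^2$. Dinh and Sibony~\cite{DS} described the commuting
endomorphisms of $\P^n$ whose degrees are multiplicatively independent, and
Kaufmann~\cite{Kaufmann} treated the remaining degrees for $n=2$. The centralizers
in the plane Cremona group of the maps with $\lambda(f)>1$ were determined by
Cantat~\cite{CantatBir} and by Blanc and Cantat~\cite{BC}.

Theorem~\ref{thm:main} allows points of indeterminacy and imposes no relation or
independence condition on the degrees. To our knowledge it is new already for
rational maps of $\P^2$. Theorem~\ref{thm:main2} includes the endomorphisms of
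$\P^n$, $n\ge 3$, with multiplicatively dependent degrees, which are covered by
neither~\cite{DS} nor~\cite{Kaufmann}. We do not classify the pairs in case~(b).
What is missing for arbitrary rational maps in dimension at least $4$ is explained in
Remark~\ref{rem:higher}.

The proofs are carried out in function fields. In Section~\ref{sec:limit}, we show
that the correspondences $f^ig^j$, $(i,j)\in\Z^2$, that become maps on a finite cover
of $X$ fill a cone with rational edges. The invariant used there is the limit degree
of Cohn~\cite{Cohn}. The argument is modeled on the theory of the scale of commuting
automorphisms due to Willis~\cite{Willis}, whose relation to difference fields
appears in~\cite{CH}. An element on an edge of the cone lifts to an infinite tower of
Galois covers, and in Section~\ref{sec:persistent} we bound the branch locus of this
tower. In dimension one, the passage to Galois closures of such covers is a method of
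Pakovich~\cite{Pakovich}. Results from birational geometry show in
Section~\ref{sec:galois} that the tower is virtually abelian, and
Section~\ref{sec:group} builds the group $A$ from it.

\section{Limit degrees}\label{sec:limit}

Let $X$ be a complex variety of dimension $n$, and let $f,g$ be commuting dominant
rational self-maps of $X$ that are not both birational. We put
$$
K:=\C(X),\qquad \sigma:=f^*,\qquad \tau:=g^*,\qquad \theta:=\sigma\tau,\qquad
d:=[K:\theta K]>1 .
$$
All fields contain $\C$, all their homomorphisms are $\C$-linear, and a dot denotes
the compositum. A subfield $E$ is \emph{stable} under $\varphi$ if
$\varphi E\subset E$. Condition (b) says that $K$ has a subfield of transcendence
degree strictly between $0$ and $n$ that is stable under $\sigma$ and $\tau$.

If $E\subset E'$ is a finite extension of finitely generated fields, both stable under
$\varphi$, then computing $[E':\varphi E]$ in two ways gives
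\begin{equation}\label{eq:degree}
[E':\varphi E']=[E:\varphi E].
\end{equation}

Let $\Omega$ be the direct limit of the system
$K\xrightarrow{\theta}K\xrightarrow{\theta}\cdots$, with $K$ embedded as the first
term. Then $\sigma$ and $\tau$ extend to commuting automorphisms of $\Omega$, and
$$
\Omega=\bigcup_{c\ge0}\theta^{-c}K .
$$
Hence the free abelian group $\Gamma$ on the symbols $\sigma,\tau$ acts on $\Omega$.
For $\gamma\in\Gamma$ and a finite extension $L$ of $K$ in $\Omega$, we put
$$
L_\gamma(j):=L\cdot\gamma L\cdots\gamma^jL .
$$
We have $L_\gamma(j+2)=L_\gamma(j+1)\cdot\gamma L_\gamma(j+1)$ and
$\gamma L_\gamma(j)\subset L_\gamma(j+1)$. Therefore the degrees
$[L_\gamma(j+1):L_\gamma(j)]$ do not increase with $j$. Their eventual value is a
positive integer $s(\gamma)$, called the \emph{limit degree} of $\gamma$.

\begin{lemma}\label{lem:limit}
The integer $s(\gamma)$ does not depend on $L$. For $\gamma,\gamma'\in\Gamma$ and
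$m\ge1$, we have $s(\gamma^m)=s(\gamma)^m$ and
$s(\gamma\gamma')\le s(\gamma)s(\gamma')$.
\end{lemma}

\begin{proof}
The integer defined by $L$ is the limit of $[L_\gamma(j):K]^{1/j}$. If
$L\subset\theta^{-c}K$, then
$$
K_\gamma(j)\subset L_\gamma(j)\subset\theta^{-c}K_\gamma(j).
$$
Since $K_\gamma(j)$ is stable under $\theta$, the last field has degree $d^c$ over the
first by~\eqref{eq:degree}. This proves the independence of $L$. For
$L=K_\gamma(m-1)$, we have $L_{\gamma^m}(j)=K_\gamma(mj+m-1)$, whence
$s(\gamma^m)=s(\gamma)^m$. Finally, by adjoining to $K$ first $\gamma^mK$ and then
$\gamma^m\gamma'^mK$, we obtain
\begin{align*}
s(\gamma\gamma')^m&\le[K\cdot\gamma^m\gamma'^mK:K]
\le[K\cdot\gamma^mK:K]\,[K\cdot\gamma'^mK:K]\\
&\le[K_\gamma(m):K]\,[K_{\gamma'}(m):K].
\end{align*}
We take $m$th roots and let $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:edge}
There is an element $\alpha\ne1$ of $\Gamma$ such that $s(\alpha)=1$ and
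$s(\alpha^m\theta^{-1})>1$ for all $m\ge0$.
\end{lemma}

\begin{proof}
In this proof we write $\Gamma=\Z^2$ additively. By Lemma~\ref{lem:limit}, the
function $\ell:=\log s$ extends to a nonnegative, subadditive and positively
homogeneous function on $\Q^2$. Such a function is Lipschitz, so it extends to
$\R^2$ with the same properties. We have
$$
\ell(\sigma)=\ell(\tau)=0,\qquad \ell(-\theta)=\log d>0 .
$$
Thus $C:=\ell^{-1}(0)$ is a closed convex cone that contains $\theta$ in its interior
and does not contain $-\theta$. Let $R$ be a ray in the boundary of $C$. For $x\in R$
and $\varepsilon>0$, the point $x-\varepsilon\theta$ is not in $C$, because otherwise
$x$ would be an interior point. Consequently,
\begin{equation}\label{eq:edge}
0<\ell(x-\varepsilon\theta)\le\varepsilon\log d .
\end{equation}
If the slope of $R$ were irrational, there would be points
$x-\varepsilon\theta\in\Z^2$ with $x\in R$ and $\varepsilon>0$ arbitrarily small. This
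contradicts~\eqref{eq:edge}, since the positive values of $\ell$ on $\Z^2$ are at
least $\log2$. So $R$ contains a nonzero point $\alpha$ of $\Z^2$, and
\eqref{eq:edge} shows that $\alpha$ has the required property.
\end{proof}

We fix such an element $\alpha$. Since $s(\alpha)=1$, the fields $K_\alpha(j)$ coincide
for large $j$. From now on, $L$ denotes this field. It is stable under $\sigma$, $\tau$
and $\alpha$. We also fix an integer $c\ge1$ such that
\begin{equation}\label{eq:sandwich}
\theta^cL\subset K\subset L .
\end{equation}

\begin{proposition}\label{prop:tower}
There are finite extensions $L_1\subset L_2\subset\cdots$ of $L$ in $\Omega$, of
unbounded degree, such that $L\cdot\alpha L_i=L_i$ for all $i$.
\end{proposition}

\begin{proof}
For fixed $i$, the fields $L\cdot\alpha^m\theta^{-i}L$ are finite over $L$ and decrease
as $m$ grows. Let $L_i$ be their eventual value. Then $L\cdot\alpha L_i=L_i$ and
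$L_i\subset L_{i+1}$. If the degrees were bounded, all $L_i$ would lie in one field
$\theta^{-b}K$. Taking $i=b+1$, we would get $\alpha^m\theta^{-1}K\subset K$ for large
$m$, in contradiction with Lemma~\ref{lem:edge}.
\end{proof}

\section{Persistent extensions}\label{sec:persistent}

Until the end of Section~\ref{sec:group}, we assume that
$$
\textit{neither {\rm (a)} nor {\rm (b)} holds.}
$$
Then no element $\sigma^i\tau^j\ne1$ of $\Gamma$ acts trivially on $K$. Indeed, for
$ij\le0$ this would give (a), and for $ij>0$ it would force both $f$ and $g$ to be
birational.

Let $M\subset\Gamma$ be the monoid generated by $\sigma$, $\tau$ and $\alpha$, and let
$\overline L$ be an algebraic closure of $\Omega$. A \emph{lift} of $\gamma\in M$ is an
automorphism of $\overline L$ that agrees with $\gamma$ on $L$. Two lifts
$\varphi,\varphi'$ of $\gamma$ satisfy
\begin{equation}\label{eq:lifts}
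\varphi'=\varphi h\quad\text{for some } h\in\Gal(\overline L/L).
\end{equation}
For a finite Galois extension $E$ of $L$ in $\overline L$, the field
$$
\gamma^*E:=L\cdot\varphi E
$$
is therefore independent of the lift $\varphi$. It is a Galois extension of $L$ of degree
at most $[E:L]$. The operations $\gamma^*$ preserve inclusions and composita, and
they commute with each other because $(\gamma\gamma')^*=\gamma^*\gamma'^*$.

We call $E$ \emph{persistent} if $\alpha^*E=E$. A compositum of two persistent
extensions is persistent, and so is $\gamma^*E$ for persistent $E$ and $\gamma\in M$.
Let $W_\infty$ be the union of all persistent extensions, and put
$$
\Pi:=\Gal(W_\infty/L).
$$
Every lift of an element of $M$ maps $W_\infty$ into itself.

\begin{lemma}\label{lem:infinite}
The group $\Pi$ is infinite.
\end{lemma}

\begin{proof}
Let $L_i=L(x)$ be as in Proposition~\ref{prop:tower}, and let $p$ be the minimal
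polynomial of $x$ over $L$. Then $L_i=L(\alpha x)$. Comparing degrees, we see that
$\alpha(p)$ is the minimal polynomial of $\alpha x$ over $L$. Thus the Galois closure
of $L_i$ is the splitting field of $p$ as well as of $\alpha(p)$, which means that it is
persistent.
\end{proof}

Let $Y$ be a smooth projective model of $L$, and let $a\colon Y\dashrightarrow Y$ be
the rational map with $a^*=\alpha$. The last part of the next proof is the argument with
logarithmic forms, going back to Jouanolou and Ghys, by which
Cantat~\cite{CantatInv} bounded the number of totally invariant hypersurfaces.

\begin{proposition}\label{prop:ramification}
Only finitely many prime divisors of $Y$ ramify in $W_\infty$.
\end{proposition}

\begin{proof}
By a valuation we mean a surjective valuation $L^\times\to\Z$ that is trivial on
$\C^\times$, and we regard the prime divisors of $Y$ as valuations. For a valuation
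$w$, we define a valuation $a(w)$ and an integer $e(w)\ge1$ by
$$
w\circ\alpha=e(w)\,a(w).
$$
The map $w\mapsto a(w)$ is surjective. Let $E$ be persistent, so that
$E=L\cdot\varphi E$ for a lift $\varphi$ of $\alpha$. The valuation $a(w)$ ramifies in
$E$ if and only if the restriction of $w$ to $\alpha L$ ramifies in $\varphi E$. This
gives two rules.
\begin{itemize}
\item[(i)] If $w$ ramifies in $E$, then so does $a(w)$.
\item[(ii)] If $a(w)$ ramifies in $E$ and $e(w)=1$, then $w$ ramifies in $E$.
\end{itemize}
Call a prime divisor $v$ of $Y$ \emph{special} if $v=a(w)$ for some $w$ that has
$e(w)>1$ or is not a prime divisor of $Y$. Since $a$ restricts to a finite \'etale
morphism between two dense open subsets of $Y$, there are only finitely many special
divisors.

Let $v$ be a prime divisor that ramifies in a persistent extension $E$. Suppose first
that $v$ lies in the forward orbit $\{u,a(u),a^2(u),\dots\}$ of a special divisor $u$.
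By (i), all members of the forward orbit of $v$ ramify in $E$, so only finitely many of
them are prime divisors of $Y$. Hence the whole forward orbit of $u$ contains only
finitely many prime divisors. As there are finitely many $u$, this case accounts for
finitely many $v$ in total, as $E$ varies.

Suppose next that $v$ lies in no such orbit, and put
$B:=\bigcup_{j\ge0}a^{-j}(v)$. By induction on $j$ and (ii), every $w\in B$ is a prime
divisor of $Y$ that ramifies in $E$. So $B$ is finite. From $a^{-1}(B)\subset B$ and
the surjectivity of $a$, we get $a^{-1}(B)=B$. Moreover $e(w)=1$ for $w\in B$. Let
$D_B$ be the sum of the members of $B$, and let $\Sigma$ be the sum of the prime
divisors contracted by $a$. Then
\begin{equation}\label{eq:invariantdivisor}
a^*D_B-D_B\ \text{ is supported on }\Sigma .
\end{equation}

Assume that the second case occurs for infinitely many $v$. Then the divisors $D_B$
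span an infinite-dimensional space $\mathcal D$ of divisors with complex coefficients.
Let $\mathcal V$ be the space of rational $1$-forms $\eta$ on $Y$ with the following
property: for some $\sum c_iD_i\in\mathcal D$, the form $\eta-\sum c_i\,dt_i/t_i$ is
regular wherever the $t_i$ are local equations of the $D_i$. The obstruction to finding
$\eta$ for a given element of $\mathcal D$ is linear and lies in the finite-dimensional
space $H^1(Y,\Omega_Y^1)$. Hence $\mathcal V$ has infinite dimension.

By~\eqref{eq:invariantdivisor}, the linear map $\eta\mapsto a^*\eta-\eta$ sends
$\mathcal V$ into the finite-dimensional space $H^0(Y,\Omega^1_Y(\Sigma))$. So the
$a$-invariant rational $1$-forms make up an infinite-dimensional complex vector
space. Choose among them a basis $\eta_1,\dots,\eta_r$ of their span over $L$. If
$\sum x_i\eta_i$ is invariant, then $\alpha x_i=x_i$ for all $i$. It follows that the
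fixed field $F$ of $\alpha$ in $L$ is larger than $\C$.

If $L$ were finite over $F$, then a power of $\alpha$ would act trivially on $L$, which
we have excluded. Thus the transcendence degree of $F$ is strictly between $0$ and
$n$. The subfield $\theta^cF$ of $K$ is stable under $\sigma$ and $\tau$, and so (b)
holds. This is a contradiction.
\end{proof}

By purity of the branch locus, $\Pi$ is a quotient of the \'etale fundamental group of a
dense open subset $U$ of $Y$. In particular, $\Pi$ is topologically finitely generated,
and it has finitely many open subgroups of each index. Let $W_N$ be the compositum of
all Galois extensions of $L$ in $W_\infty$ of degree at most $N$. Then
$$
L=W_1\subset W_2\subset\cdots
$$
are finite Galois extensions of $L$ with union $W_\infty$. Since $\gamma^*$ does not
increase degrees, every lift of an element of $M$ maps $W_N$ into itself. We denote by
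$\SSS$ the monoid of all lifts of elements of $M$. It contains
$\Gal(\overline L/L)$.

\begin{lemma}\label{lem:primitive}
A subfield of $W_N$ that is stable under $\SSS$ has transcendence degree $0$ or $n$.
\end{lemma}

\begin{proof}
Such a subfield $E$ is stable under $\Gal(W_N/L)$, so it is finite over $E\cap L$. The
subfield $\theta^c(E\cap L)$ of $K$ is stable under $\sigma$ and $\tau$, and (b) does
not hold.
\end{proof}

\section{The Galois group of the tower}\label{sec:galois}

We attribute to a function field the birational properties of its smooth projective
models. Four known results will be used. The first was proved by Prokhorov and
Shramov under a boundedness conjecture that was later established by Birkar.

\begin{theorem}[\cite{PS,Birkar}]\label{thm:Jordan}
There is a constant $J(n)$ such that every finite group of birational automorphisms of
a rationally connected complex variety of dimension $n$ has an abelian subgroup of
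index at most $J(n)$.
\end{theorem}

A finite surjective morphism of normal varieties is \emph{quasi-\'etale} if it is \'etale
in codimension one. The second part of the next theorem rests on the work of Nakayama
and Zhang~\cite{NZ}.

\begin{theorem}[\cite{GKP}]\label{thm:GKP}
{\rm (1)} Let $V_0\leftarrow V_1\leftarrow\cdots$ be quasi-\'etale morphisms of normal
projective varieties, such that $V_0$ is klt and each $V_j\to V_0$ is Galois. Then
$V_{j+1}\to V_j$ is \'etale for all large $j$.

{\rm (2)} A normal projective variety that is not uniruled and has a polarized
endomorphism admits a quasi-\'etale cover by an abelian variety.
\end{theorem}

The third result combines the equivariant minimal model program with abundance.

\begin{theorem}[see \cite{Abundance,Prokhorov}]\label{thm:MMP}
Let $G$ be a finite group of birational automorphisms of a variety of dimension at most
$3$ that is not uniruled. Then $G$ acts biregularly on a projective model with terminal
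singularities and semiample canonical divisor.
\end{theorem}

The last result is classical for curves and surfaces. For threefolds it is due to
Koll\'ar, Namikawa and Steenbrink.

\begin{theorem}[\cite{NS}]\label{thm:pi1}
The fundamental group of a smooth projective variety of dimension at most $3$ and of
Kodaira dimension $0$ has an abelian subgroup of finite index.
\end{theorem}

The following proposition is the only place where the hypotheses that distinguish
Theorems~\ref{thm:main} and~\ref{thm:main2} are needed.

\begin{proposition}\label{prop:abelian}
Suppose that $n\le3$, or that $X$ is normal and projective and $f$ is a polarized
endomorphism. Then $\Gal(W_\infty/W_N)$ is abelian for large $N$.
\end{proposition}

\begin{proof}
It suffices to find an open abelian subgroup of $\Pi$. The maximal rationally connected
fibration is functorial for dominant rational maps~\cite[IV.5.5]{Kollar}. By
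Lemma~\ref{lem:primitive}, each $W_N$ is therefore rationally connected or not
uniruled.

Suppose that all $W_N$ are rationally connected. By Theorem~\ref{thm:Jordan}, for each
$N$ some open subgroup of $\Pi$ of index at most $J(n)$ has abelian image in
$\Gal(W_N/L)$. One of these finitely many subgroups serves for infinitely many $N$,
and it is abelian. We may thus assume that $W_N$ is not uniruled for $N\ge N_0$, and
we consider only such $N$.

Suppose that $f$ is polarized. Let $X_N$ be the normalization of $X$ in $W_N$. A lift of
$\sigma$ defines a polarized endomorphism of $X_N$. By Theorem~\ref{thm:GKP}(2), the
canonical divisor of $X_N$ is $\Q$-linearly trivial. The ramification formula then shows
that $X_N\to X_{N_0}$ is quasi-\'etale. Choose a quasi-\'etale cover $A_0\to X_{N_0}$
by an abelian variety. The extension $W_\infty\cdot\C(A_0)$ of $\C(A_0)$ is unramified
over $A_0$ by purity, and hence it is abelian. Its Galois group is an open subgroup of
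$\Pi$.

Suppose finally that $n\le3$. The ratios of pluricanonical forms of equal weight generate
a subfield of $W_N$ that is stable under $\SSS$. The field $W_N$ is not of general type,
because a lift of $\theta$ has degree $d>1$ on it. By Lemma~\ref{lem:primitive} and
Theorem~\ref{thm:MMP}, the field $W_N$ has a terminal projective model $V_N$ with
$K_{V_N}\sim_{\Q}0$ on which $\Gal(W_N/W_{N_0})$ acts. Let $Q_N$ be the quotient by
this action. It is a normal model of $W_{N_0}$.

Let $\omega$ be a nowhere vanishing section of $mK_{V_{N_0}}$ for some $m\ge1$. Its
order along every divisor on every model of $W_{N_0}$ is nonnegative. Since $V_{N_0}$
is terminal, the order is zero only for the prime divisors of $V_{N_0}$. The divisor of the
pull-back of $\omega$ to $V_N$ is effective and $\Q$-linearly trivial, so it is zero. If a
prime divisor $D$ of $Q_N$ has ramification index $e$ in $V_N$, we obtain
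$$
e\,\ord_D(\omega)+m(e-1)=0 .
$$
Hence $e=1$ and $\ord_D(\omega)=0$. This shows that $V_N\to Q_N$ is quasi-\'etale,
that $Q_N$ has canonical singularities, and that each prime divisor of $Q_N$ is also a
prime divisor of $V_{N_0}$.

By Proposition~\ref{prop:ramification}, only finitely many prime divisors of $V_{N_0}$
ramify in $W_\infty$. Choose $N_1$ such that all of them ramify in $W_{N_1}$. Then
none of them is a divisor of $Q_{N_1}$. So the normalizations of $Q_{N_1}$ in the
fields $W_N$ form a tower of quasi-\'etale Galois covers. By
Theorem~\ref{thm:GKP}(1), this tower is \'etale above some level $N_2$. It follows
that $\Gal(W_\infty/W_{N_2})$ is a quotient of the \'etale fundamental group of a
smooth projective model of $W_{N_2}$. We conclude by Theorem~\ref{thm:pi1}.
\end{proof}

\begin{remark}\label{rem:higher}
The bound $n\le3$ enters only through Theorems~\ref{thm:MMP} and~\ref{thm:pi1}. Both
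statements are expected to be true in all dimensions, and Theorem~\ref{thm:main}
holds in every dimension in which they are.
\end{remark}

\section{Constructing the algebraic group}\label{sec:group}

We now prove Theorems~\ref{thm:main} and~\ref{thm:main2} by showing that (c) holds.
By Lemma~\ref{lem:infinite} and Proposition~\ref{prop:abelian}, we can fix $W:=W_N$
such that $\Gal(W_\infty/W)$ is infinite and abelian. We put $G:=\Gal(W/L)$ and fix a
lift $\tilde\theta$ of $\theta$. Group laws are written additively, and $\Phi_\lin$
denotes the isogeny underlying an affine map $\Phi$.

\medskip
\noindent
(1) \emph{There is a nonconstant rational map $\mu$ from a model of $W$ to a torus or
an abelian variety $S$, such that each $\varphi\in\SSS$ induces through $\mu$ a unique
affine map $\Phi$ of $S$.}

If $W$ has positive irregularity, we take the Albanese map. Suppose that the irregularity
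is zero. The group $P:=W^\times/\C^\times$ is free abelian, since it embeds in a group
of divisors. By Kummer theory,
$$
\XXX:=\{\,x\otimes\tfrac1m \mid x\in W^\times,\ x^{1/m}\in W_\infty\,\}
\subset P\otimes\Q/\Z
$$
is an infinite subgroup. Each $\varphi\in\SSS$ maps $\XXX$ into itself.

Let $U_W$ be the normalization in $W$ of the open set $U$ of
Section~\ref{sec:persistent}, and put
$\Lambda_0:=\mathcal O(U_W)^\times/\C^\times$. This is a saturated subgroup of finite
rank of $P$. If $x\otimes\frac1m\in\XXX$, then the divisor of $x$ on $U_W$ has the form
$mD$, because $W_\infty$ is unramified over $U_W$. Taking the class of $D$ defines a
homomorphism from $\XXX$ to the torsion subgroup of $\Pic(U_W)$, whose kernel lies in
$\Lambda_0\otimes\Q/\Z$. Since the irregularity is zero, $\Pic(U_W)$ is finitely
generated. Thus a subgroup of finite index of $\XXX$ lies in $\Lambda_0\otimes\Q/\Z$.
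As $\XXX$ is infinite, it follows that no positive integer annihilates it.

Let $\Lambda\subset P$ be a saturated subgroup of the least possible rank such that
$$
m\XXX\subset\Lambda\otimes\Q/\Z\quad\text{for some }m\ge1 .
$$
By what we have just seen, its rank is finite and positive. For $\varphi\in\SSS$,
consider the composite
$$
\psi\colon\Lambda\xrightarrow{\ \varphi\ }P\longrightarrow P/\Lambda .
$$
Since $\varphi(m\XXX)\subset m\XXX$, the map $\psi\otimes\Q/\Z$ vanishes on $m\XXX$.
The group $P/\Lambda$ is free, so by the theory of elementary divisors the kernel of
$\psi\otimes\Q/\Z$ contains $(\ker\psi)\otimes\Q/\Z$ with finite index. The minimality of
$\Lambda$ now gives $\ker\psi=\Lambda$. In other words,
$\varphi\Lambda\subset\Lambda$.

Let $x_1,\dots,x_r\in W^\times$ represent a basis of $\Lambda$. Then each
$\varphi(x_i)$ is, in a unique way, a constant times a monomial in $x_1,\dots,x_r$. The
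matrix of exponents is nonsingular, because $\varphi$ is injective on $P$. So
$\mu:=(x_1,\dots,x_r)$ and $S:=(\C^\times)^r$ have the required property.

\medskip
\noindent
(2) \emph{The closure $Z$ of the image of $\mu$ is a coset of a connected subgroup of
dimension $n$.}

The subfield $\C(Z)$ of $W$ is stable under $\SSS$, so $\dim Z=n$ by
Lemma~\ref{lem:primitive}. Let $\Theta$ be the affine map induced by $\tilde\theta$, and
put
$$
T_j:=\{\,t\in\ker\Theta_\lin^j \mid Z+t=Z\,\}.
$$
These finite groups form an increasing sequence. For a general $z\in Z$, the fiber of
$\Theta^j|_Z$ through $z$ is $z+T_j$. Hence $|T_j|=d^j$ by~\eqref{eq:degree}. The
identity component $H$ of the Zariski closure of $\bigcup_jT_j$ therefore has positive
dimension.

Let $\Phi$ be induced by $\varphi\in\SSS$. As $\Gamma$ is commutative,
$\varphi\tilde\theta^j$ and $\tilde\theta^j\varphi$ are lifts of the same element.
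By~\eqref{eq:lifts}, we have
$$
\Theta^j\circ\Phi=h_S\circ\Phi\circ\Theta^j,
$$
where $h_S$ is induced by an element of $G$. So $\Phi_\lin$ preserves
$\ker\Theta_\lin^j$. Since $\Phi(Z)=Z$, it also preserves the stabilizer of $Z$. It
follows that $\Phi_\lin(T_j)\subset T_j$ and $\Phi_\lin(H)\subset H$. The function field
of $Z/H$ is thus stable under $\SSS$, and its transcendence degree is less than $n$. By
Lemma~\ref{lem:primitive}, the variety $Z$ is a coset of $H$.

We choose an origin and regard $Z$ as a torus or an abelian variety. Note that
$\bigcup_jT_j$ is Zariski dense in the group of translations of $Z$.

\medskip
\noindent
(3) \emph{The normalization $A$ of $Z$ in $W$ is \'etale over $Z$.}

The fields $\C(Z)\cdot\tilde\theta^jW$ decrease with $j$, so they are equal to one
field $E$ for $j\ge j_0$. For every $j\ge0$, we then have
$$
E=\C(Z)\cdot\tilde\theta^jE,\qquad
[\tilde\theta^jE:\tilde\theta^j\C(Z)]=[E:\C(Z)] .
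$$
Hence the normalization $Z_E\to Z$ of $Z$ in $E$ is isomorphic to its own pull-back by
the \'etale map $\Theta^j$. Its branch divisor is therefore invariant under $T_j$ for all
$j$, and so it is empty. By purity, $Z_E\to Z$ is \'etale. The inclusion
$\tilde\theta^{j_0}W\subset E$ shows that the \'etale cover
$$
Z_E\longrightarrow Z\xrightarrow{\ \Theta^{j_0}\ }Z
$$
factors through $A\to Z$. This proves the claim.

A connected finite \'etale cover of a complex torus $(\C^\times)^n$ or of an abelian
variety is a variety of the same kind. Each $\varphi\in\SSS$ induces a finite morphism
of $Z$, and hence a finite morphism of $A$. Such a morphism is an affine map. Thus
$\SSS$ acts on $W=\C(A)$ through affine maps of $A$.

\medskip
\noindent
(4) \emph{We may assume that $G$ contains no translation of $A$ other than the
identity.}

For $\varphi\in\SSS$ and $h\in G$, formula~\eqref{eq:lifts} gives a unique $h'\in G$
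with
\begin{equation}\label{eq:twist}
h\varphi=\varphi h'\quad\text{on } W .
\end{equation}
The map $h\mapsto h'$ is an endomorphism of $G$. The linear parts of $h$ and $h'$ are
intertwined by an isogeny, so $h$ is a translation if and only if $h'$ is one. Let $G_0$
be the normal subgroup of translations in $G$. Then $W^{G_0}$ is stable under $\SSS$,
and we replace $W$, $A$ and $G$ by $W^{G_0}$, $A/G_0$ and $G/G_0$. After this
replacement, the map $h\mapsto h'$ is injective, and hence bijective.

\medskip
\noindent
(5) \emph{The field $K$ is the fixed field of a finite group of affine automorphisms of
$A$.}

Let $c$ be as in~\eqref{eq:sandwich}. The field $\tilde\theta^cW$ is the fixed field in
$W$ of a finite group $T$ of translations. By~\eqref{eq:twist} and Step (4), an element
$\tilde\theta^c(x)$ with $x\in W$ is fixed by $G$ if and only if $x$ is fixed by $G$. So the
group generated by $T$ and $G$ has the fixed field $\theta^cL$. It is therefore finite
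and equal to $\Gal(W/\theta^cL)$. Since $\theta^cL\subset K\subset W$, the field $K$ is
the fixed field of a subgroup $\Delta$ of this group.

\medskip
Thus $X$ is birational to $A/\Delta$, and lifts of $\sigma$ and $\tau$ give affine maps of
$A$ that induce $f$ and $g$. This completes the proof of Theorems~\ref{thm:main}
and~\ref{thm:main2}. \qed

\section{Birational maps of surfaces}\label{sec:surfaces}

We prove Corollary~\ref{cor:main}. By the product formula for dynamical
degrees~\cite{DN}, the number $\lambda$ is unchanged by generically finite
semiconjugacies, and it is equal to $1$ for a birational map of a surface that preserves
a fibration. Let $f$ be birational with $\lambda(f)>1$.

Suppose that $f$ commutes with a map $g$ of degree greater than $1$. A relation
$f^i=g^j$ would give $j=0$ by comparison of degrees, and then $i=0$. Case (b) is
excluded by $\lambda(f)>1$. By Theorem~\ref{thm:main}, the surface $X$ is birational to
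a quotient $A/\Delta$, and $f$ is induced by an affine map $F$ of $A$. This map is an
automorphism by~\eqref{eq:degree}. If $A$ is a torus, then $\lambda(f)=\lambda(F)$ is
the spectral radius of an element of $\mathrm{GL}_2(\Z)$. If $A$ is an abelian surface,
it is an eigenvalue of an isometry of the N\'eron--Severi lattice of $A$, whose rank is
at most $4$. In both cases, $\lambda(f)$ is a unit of degree at most $4$.

Conversely, suppose that $f$ is induced on $A/\Delta$ by an affine automorphism $F$.
Then $F$ normalizes $\Delta$. For $j\ge1$, the kernel of $F_\lin^j-1$ is finite.
Otherwise $F^j$ would be a translation or would preserve a fibration, and we would have
$\lambda(F)=1$. Hence $F$ has a fixed point, which we take as the origin, and all periodic
points of $F$ are torsion points. The orbit of the origin under $\Delta$ is a finite
$F$-invariant set, so it is annihilated by some integer $m\ge1$. Multiplication by $m+1$
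then commutes with $F$ and with every element of $\Delta$. It induces a rational
self-map of $X$ of degree greater than $1$ that commutes with $f$. \qed

\section{Examples}\label{sec:examples}

\begin{example}
The element $\alpha$ need not be a composite of $f$ and $g$. Take $X=\P^1$,
$f(z)=z^{12}$ and $g(z)=z^{18}$. Then $\Omega$ is the union of the fields
$\C(z^{1/6^b})$, and $\sigma^i\tau^j$ sends $z$ to $z^r$ with
$$
r=2^{2i+j}\,3^{i+2j}.
$$
The limit degree $s(\sigma^i\tau^j)$ is the denominator of $r$. So the cone in the proof
of Lemma~\ref{lem:edge} is given by $2i+j\ge0$ and $i+2j\ge0$. We can take
$\alpha=\sigma^2\tau^{-1}$, which sends $z$ to $z^8$. Then $L=K$, and the tower of
Proposition~\ref{prop:tower} is $L_i=\C(z^{1/27^i})$.
\end{example}

\begin{example}
Case (b) cannot be omitted from Theorem~\ref{thm:main}. Let $B$ be a curve of genus
$2$, and consider the maps $(b,z)\mapsto(b,z^2)$ and $(b,z)\mapsto(b,z^3)$ of
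$B\times\P^1$. They commute and do not satisfy (a). They do not satisfy (c) either,
because neither a torus nor an abelian variety dominates $B$.
\end{example}

\begin{example}
Let $E$ be an elliptic curve, and let $X$ be the Kummer $K3$ surface of $E\times E$. The
matrices
$$
\begin{bmatrix}2&1\\1&1\end{bmatrix}
\quad\text{and}\quad
\begin{bmatrix}2&0\\0&2\end{bmatrix}
$$
induce an automorphism $f$ of $X$ with $\lambda(f)=(7+3\sqrt5)/2$ and a rational
self-map of degree $16$ that commutes with $f$. In contrast, the H\'enon map
$(x,y)\mapsto(y,\,y^2-x)$ has dynamical degree $2$, which is not a unit. By
Corollary~\ref{cor:main}, every dominant rational self-map of $\P^2$ that commutes with
it is birational.
\end{example}

\end{document}
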